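\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pur}{pur}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\one{\mathbf 1}
\def\sig{\varsigma}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cQ{\mathcal Q}
\def\cQg{\mathcal Q^{\rm gr}}
\def\sS{\mathscr S}
\def\la{\langle}
\def\ra{\rangle}

\title[Bell inequalities in quantum networks]{Bell inequalities in quantum networks: positivity, optimization and undecidability}
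\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines the quantum networks for which the largest violation of a polynomial Bell inequality can be approximated algorithmically from above. Sources are independent, and locality is modeled by commuting operators. Once redundant sources are removed, such an approximation exists if and only if no two parties share two sources. For these networks, which include the triangle and all networks with bipartite sources, an archimedean Positivstellensatz yields a convergent hierarchy of semidefinite programs. For every other network, no computable sequence of upper bounds converges in general. It is also shown that the quantum inflation hierarchy is complete for the triangle, and incomplete for a five-party network with bipartite sources. The proofs use real algebra, Doplicher--Roberts duality and $\mathrm{MIP}^*=\mathrm{RE}$.
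\end{abstract}

\maketitle

\section{Introduction}

This paper studies the correlations that separated parties can produce by measuring quantum systems sent to them by several independent sources. The aim is to certify the polynomial inequalities that these correlations satisfy. For a single source, this is achieved by the Navascu\'es--Pironio--Ac\'in hierarchy \cite{NPA} of semidefinite programs (SDPs). That hierarchy converges to the commuting operator value. Since the tensor product value cannot be approximated from above \cite{MIP}, we work with commuting operators throughout.

Klep, Magron, Vol\v{c}i\v{c} and Wang \cite{KMVW} proved an archimedean Positivstellensatz for state polynomials. From it they derived, for any network, an SDP hierarchy converging to the largest violation of a polynomial Bell inequality over \emph{reduced} quantum models \cite[Theorems B and C]{KMVW}. A reduced model only asks that the state factorize over parties without a common source. This captures independence of the sources in the bilocal scenario \cite{LG,RXL}, but not on a line of four parties \cite{XKR}. In the triangle, where any two parties share a source, it imposes no independence at all.

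The main candidate for treating independent sources in full is the quantum inflation hierarchy of Wolfe et al.\ \cite{Wol}, whose classical counterpart is complete \cite{NW}. Ligthart, Gachechiladze and Gross \cite{LGG} proved convergence of a variant with a bound on Schmidt ranks, but this variant no longer gives upper bounds for unrestricted models. Completeness of quantum inflation was established for the bilocal scenario by Ligthart and Gross \cite{LG}, and recently for all tree networks by Xu, Klep and Renou \cite{XKR}. To our knowledge, no convergent hierarchy of upper bounds was known for the triangle. In the negative direction, Moradi Kalarde et al.\ \cite{MK} used fermions to show that an extension of inflation to experiments with hidden rewiring does not converge to the tensor product correlations. They left the case of a fixed network open.

\subsection*{Contributions and main results}
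We remove the word ``reduced'' from \cite[Theorem C]{KMVW} for exactly those networks where this is possible. Let $\cQ$ be the set of correlations of a network with independent sources (Definition \ref{d:model}); this is the set considered in \cite{LG,XKR}. A \emph{Bell polynomial} $\cB$ is a real polynomial in the entries of a correlation, and we write $\beta(\cB)=\sup_{\cQ}\cB$. Call a network \emph{square-free} if no two parties share two sources.

In Section \ref{s:prelim} we attach to a network an algebra of state polynomials and two convex cones in it. The cone $\Sigma$ consists of sums of states of hermitian squares. The cone $\Pi$ consists of sums of squared Hilbert--Schmidt norms of partial traces.

\begin{thmA}[Theorem \ref{t:pos}]\label{t:A}
Let $\cB$ be a Bell polynomial of a square-free network. Then $\cB\ge0$ on $\cQ$ if and only if $\cB+\varepsilon\in\Sigma+\Pi$ for every $\varepsilon>0$.
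\end{thmA}

A source is \emph{redundant} if all of its parties have access to one and the same other source. Deleting it does not change $\cQ$. After such deletions, every network with bipartite sources is square-free. Our main result is the following dichotomy.

\begin{thmA}[Corollaries \ref{c:sdp} and \ref{c:no}]\label{t:B}
Fix a network without redundant sources.
\begin{enumerate}[\rm (1)]
\item If it is square-free, then $\cQ$ is compact, and an explicit SDP hierarchy produces upper bounds decreasing to $\beta(\cB)$ for every Bell polynomial $\cB$.
\item Otherwise, no algorithm produces upper bounds converging to $\beta(\cB)$ for every Bell polynomial $\cB$ with rational coefficients.
\end{enumerate}
\end{thmA}

The smallest network covered by (2) has four parties and two sources. Omitting $\Pi$ from the hierarchy in (1) gives quantum inflation, whose limit we identify as well.

\begin{thmA}[Corollary \ref{c:sdp}, Theorem \ref{t:cactus} and Proposition \ref{p:theta}]\label{t:C}
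On a square-free network, quantum inflation converges to the set of fermionic correlations. This set equals $\cQ$ if no edge of the incidence graph lies on two cycles; in particular, quantum inflation is complete for the triangle. It is strictly larger than $\cQ$ for a network with five parties and six bipartite sources.
\end{thmA}

We obtain no rates of convergence, and we do not classify the square-free networks on which inflation without $\Pi$ is complete.

For Theorem \ref{t:A}, we turn a limit point of the hierarchy into a symmetric $C^*$-tensor category. The key step, in Section \ref{s:cat}, shows that the correlations depend only on the dualizable objects of this category. The Doplicher--Roberts theorem then supplies graded Hilbert spaces, and $\Pi$ excludes the odd ones (Section \ref{s:pos}). Section \ref{s:inf} treats inflation, and Section \ref{s:no} proves Theorem \ref{t:B}(2).

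Several ingredients have precedents. Compression to a tensor product of source spaces is used in \cite{LG,RXL}. The cone $\Pi$ is modeled on Szegedy's edge reflection positivity \cite{Sze}. Lemma \ref{l:zig} resembles a step in Okounkov's proof of Thoma's theorem \cite{Oko}, and Proposition \ref{p:count} is an analog of the counting lemma for graph limits. Section \ref{s:no} was suggested by the role of the approximately inner flip in \cite{Con}.

\section{Preliminaries}\label{s:prelim}

\subsection{Networks and their models}
A \emph{network} consists of parties $m=1,\dots,M$, a finite set $S$ of sources, and nonempty sets $S_m\subseteq S$. Put $N_s=\{m\colon s\in S_m\}$. The \emph{incidence graph} joins $s$ to $m$ when $s\in S_m$. The network is square-free when this graph has no $4$-cycle. Each party has finitely many inputs $i$ and outputs $j$; their numbers are part of the data of a Bell polynomial. Hilbert spaces are complex, and a \emph{reflection} is a self-adjoint unitary.

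\begin{definition}\label{d:model}
A \emph{quantum model} consists of
\begin{enumerate}[(i)]
\item for each $s\in S$, a Hilbert space $H_s$, a unit vector $\Omega_s\in H_s$, and mutually commuting von Neumann algebras $\cF_{s,m}$ on $H_s$, $m\in N_s$;
\item for each $m$ and $i$, a positive operator-valued measure (POVM) $(E_{m,i,j})_j$ in $\overline\bigotimes_{s\in S_m}\cF_{s,m}$.
\end{enumerate}
With $\Omega=\bigotimes_s\Omega_s$, its correlation is
\begin{equation}\label{e:corr}
p(j_1,\dots,j_M|i_1,\dots,i_M)=\la\Omega,E_{1,i_1,j_1}\cdots E_{M,i_M,j_M}\Omega\ra .
\end{equation}
The set of these correlations is $\cQ$.
\end{definition}

If $N_t\subseteq N_s$ for some $t\neq s$, then $H_t$ can be absorbed into $H_s$. Thus redundant sources may indeed be deleted.

\begin{definition}
A \emph{graded} (or \emph{fermionic}) \emph{model} of a square-free network consists of $\mathbb Z_2$-graded Hilbert spaces $H_s$, even unit vectors $\Omega_s\in H_s$, and POVMs $(E_{m,i,j})_j$ of even operators on $\bigotimes_{s\in S_m}H_s$. These operators are extended to $\bigotimes_{s\in S}H_s$ with the Koszul sign rule, and those of different parties are required to commute. The set of the resulting correlations \eqref{e:corr} is $\cQg$.
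\end{definition}

\begin{lemma}\label{l:models}
\begin{enumerate}[\rm (1)]
\item Every correlation in $\cQ$ or $\cQg$ comes from a \emph{projective} model, that is, one in which all $E_{m,i,j}$ are projections.
\item For a square-free network, $\cQ$ is the set of correlations of trivially graded models.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a POVM $E_1,\dots,E_k$, let $V$ be the column with entries $E_j^{1/2}$. Then $U=\left(\begin{smallmatrix}0&V^*\\V&1-VV^*\end{smallmatrix}\right)$ is a reflection. The projections $U(e_{00}+e_{11})U,Ue_{22}U,\dots,Ue_{kk}U$ sum to $1$ and have upper left corners $E_1,\dots,E_k$. It therefore suffices to give each party an even ancilla $\C^{k+1}$, in its first basis state, as part of one of its sources.

(2) Given a trivially graded model, let $\cF_{s,m}$ be generated by the \emph{slices} of the $E_{m,i,j}$ at $s$, obtained by taking matrix coefficients in all other tensor factors. Two parties in $N_s$ share no other source, so their slices commute. Each $E_{m,i,j}$ commutes with every $\cF_{s,m}'$, and hence lies in $\overline\bigotimes_s\cF_{s,m}$ by the commutation theorem \cite[Theorem IV.5.9]{Tak}. The converse is clear.
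\end{proof}

We also need the standard consequence of a maximal CHSH violation.

\begin{lemma}\label{l:chsh}
Let the reflections $A_1,A_2$ commute with the reflections $B_1,B_2$, and put $B_\pm=(B_1\pm B_2)/\sqrt2$. If $\la\xi,(A_1B_++A_2B_-)\xi\ra=2\|\xi\|^2$, then
$$A_1\xi=B_+\xi,\qquad A_2\xi=B_-\xi,\qquad (A_1A_2+A_2A_1)\xi=0.$$
\end{lemma}

\begin{proof}
We have $(A_1-B_+)^2+(A_2-B_-)^2=4-2(A_1B_++A_2B_-)$ and $B_+B_-+B_-B_+=0$.
\end{proof}

\subsection{State polynomials of a network}
A \emph{colored set} is a finite set $W$ with a map to $S$. Its elements stand for copies of sources, and all injections are assumed to preserve colors. Let $\cA_W$ be the unital complex $\star$-algebra generated by projections $x^\kappa_{m,i,j}$, where $\kappa\subseteq W$ is mapped bijectively onto $S_m$, subject to the following relations:
\begin{enumerate}[(a)]
\item for fixed $m,i,\kappa$, the $x^\kappa_{m,i,j}$ are orthogonal and sum to $1$;
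\item $x^\kappa_{m,i,j}$ commutes with $x^{\kappa'}_{m',i',j'}$ if $m\ne m'$ or $\kappa\cap\kappa'=\emptyset$.
\end{enumerate}
This is the algebra used in quantum inflation \cite{Wol}. It is the group algebra of a graph product of finite cyclic groups, so it is spanned by unitaries. An injection $\iota\colon W\to W'$ induces a homomorphism $\cA_W\to\cA_{W'}$. For $f\in\cA_W$ and $g\in\cA_{W'}$, let $f\otimes g$ be the product of their commuting images in $\cA_{W\sqcup W'}$.

Let $\sS$ be the vector space spanned by symbols $\sig(f)$, for $f\in\cA_W$ and all $W$, that are linear in $f$ and satisfy $\sig(\iota f)=\sig(f)$. It is a commutative unital $\star$-algebra under
$$\sig(f)\sig(g)=\sig(f\otimes g),\qquad \sig(f)^\star=\sig(f^\star).$$
For a single source, $\sS$ is the algebra of complex state polynomials of \cite{KMVW} modulo the relations of a Bell scenario. We view a Bell polynomial as a self-adjoint element of $\sS$, by substituting $\sig(x_{1,i_1,j_1}\cdots x_{M,i_M,j_M})$ for the entry \eqref{e:corr}. Here $W=S$, and the superscripts $\kappa=S_m$ are omitted.

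For $F\subseteq W$, let $\tau_F$ be the automorphism of $\cA_{W\sqcup W}$ that exchanges the two copies of $F$. Let $\Sigma$ and $\Pi$ be the convex cones generated, respectively, by the self-adjoint elements
\begin{equation}\label{e:cones}
\sig(f^\star f)\qquad\text{and}\qquad
\sum_{k,l}\sig\big(\tau_F(f_k\otimes g_l)^\star\,(g_k\otimes f_l)\big),
\end{equation}
where $F\subseteq W$ and $f,f_k,g_k\in\cA_W$ are arbitrary.

A projective quantum or graded model represents $\cA_W$ on a tensor product of copies of the $H_s$, one for each element of $W$. Let $\Omega_W$ be the corresponding product vector. Then $\sig(f)\mapsto\la\Omega_W,f\Omega_W\ra$ is a $\star$-character of $\sS$, and it is nonnegative on $\Sigma$. For a quantum model it is also nonnegative on $\Pi$, since it maps the second element of \eqref{e:cones} to
$$\Big\|\sum_k\tr_{W\setminus F}|f_k\Omega_W\ra\la g_k\Omega_W|\Big\|_{\rm HS}^2 .$$

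\section{A categorical perspective on network correlations}\label{s:cat}

In this section $\cC$ is a symmetric $C^*$-tensor category with direct sums, subobjects and $\End(\one)=\C$. We do not assume that conjugates exist. We write $XY$ for $X\otimes Y$, and omit flips and identity morphisms when it is clear on which factors a morphism acts.

\subsection{Finite objects}
An object $U$ is \emph{finite} if it has a conjugate. This means that there are $r\colon\one\to\bar UU$ and $\bar r\colon\one\to U\bar U$ with $(\bar r^*\otimes1)(1\otimes r)=1_U$ and $(r^*\otimes1)(1\otimes\bar r)=1_{\bar U}$. Finite objects have finite-dimensional endomorphism algebras, and they are closed under tensor products, direct sums, subobjects and conjugates \cite[Chapter 2]{NT}.

A projection $e\in\End(X)$ is \emph{finite} if the subobject $eX$ is finite. A morphism $T\colon U\to X$ with $U$ finite has a finite range projection, because $T^*T$ has finite spectrum. Hence the finite projections on $X$ form a directed set. Passing from $U\to XV$ to $U\bar V\to X$, we also obtain:
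\begin{equation}\label{e:F}
\text{if $U,V$ are finite and $T\colon U\to XV$, then $(e\otimes1)T=T$ for some finite $e$ on $X$.}
\end{equation}

For finite $U$, a faithful trace on $\End(U)$ makes $\Hom(U,XZ)$ a Hilbert space, with a norm equivalent to the given one. As $e$ increases through the finite projections on $X$, the operators $e\otimes1_Z$ converge strongly on this space to a projection $P_X$. For every $T\colon X\to X'$ we have
\begin{equation}\label{e:nat}
TP_X=P_{X'}T .
\end{equation}
Indeed, $Te$ has a finite range projection, so $TP_X=P_{X'}TP_X$. Now apply the same to $T^*$ and take adjoints. Clearly $P_X$ also commutes with morphisms acting on $Z$.

\begin{lemma}\label{l:zig}
Let $U,V$ be finite, $\xi\colon U\to YZ$ and $\eta\colon V\to XY$. Put
$$T=(\eta^*\otimes1_Z)(1_X\otimes\xi)\colon XU\to VZ.$$
Then $\|(1_V\otimes(1-e))T\|\to0$ as $e$ increases through the finite projections on $Z$.
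\end{lemma}

\begin{proof}
First let $U=V=\one$. Write $\check\xi\colon\one\to ZY$ and $\check\eta\colon\one\to YX$ for the flipped morphisms, and set
$$\rho=(\xi^*\otimes1_Y)(1_Y\otimes\check\xi)\in\End(Y),\qquad
\rho'=(\check\xi^*\otimes1_Z)(1_Z\otimes\xi)\in\End(Z).$$
In Hilbert spaces these are the reduced density operators of $\xi$. Comparing string diagrams shows that $\rho$ and $\rho'$ are self-adjoint, and that
\begin{equation}\label{e:rho}
(\rho\otimes1)\xi=(1\otimes\rho')\xi,\qquad
T^*T=(\eta^*\otimes1_X)(1_X\otimes\rho\otimes1_X)(1_X\otimes\check\eta).
\end{equation}
Moreover $\|\rho\|\le\|\xi\|^2$, and replacing $\xi$ with $(h\otimes1)\xi$ for $h=h^*$ replaces $\rho$ with $h\rho h$.

Fix $\delta>0$, and let $t_1,\dots,t_n$ be distinct spectral values of $\rho$ with $|t_k|\ge\delta$. Choose continuous functions $h_k\colon\R\to[0,1]$ with disjoint supports and $h_k(t_k)=1$. Since $\End(\one)=\C$,
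$$n\delta\le\sum_k\|h_k(\rho)\rho h_k(\rho)\|\le\sum_k\xi^*(h_k(\rho)^2\otimes1)\xi\le\|\xi\|^2 .$$
Thus the spectrum of $\rho$, and likewise that of $\rho'$, can accumulate only at $0$. So the spectral projections $e_Y,e_Z$ of $\rho,\rho'$ for the set $\{|t|\ge\delta\}$ belong to $\cC$. By \eqref{e:rho},
$$\xi_0:=(e_Y\otimes1)\xi=(1\otimes e_Z)\xi.$$
On $e_YY$ and $e_ZZ$ the morphisms $\rho$ and $\rho'$ are invertible. The pair $\bar r=\xi_0$ and $r=(1\otimes\rho^{-1})\check\xi_0=(\rho'^{-1}\otimes1)\check\xi_0$ solves the conjugate equations for these two objects. Hence $e_Z$ is finite. The second identity in \eqref{e:rho}, applied to $\xi-\xi_0$, gives $\|(1-e_Z)T\|^2\le\delta\|\eta\|^2$. This proves the claim for $U=V=\one$.

In general, $\xi$ and $\eta$ correspond to morphisms $\one\to Y(Z\bar U)$ and $\one\to(\bar VX)Y$. The first case applies to the resulting $T'\colon\bar VX\to Z\bar U$. By \eqref{e:F}, every finite projection on $Z\bar U$ lies below $e\otimes1$ for some finite $e$ on $Z$. Finally, $T$ is the composition of $1_V\otimes T'\otimes1_U$ with morphisms that do not act on $Z$.
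\end{proof}

\subsection{A counting lemma}
Fix a square-free network and objects $X_s$ for $s\in S$. Write $X_{S'}=\bigotimes_{s\in S'}X_s$ for $S'\subseteq S$. For finite $U$, the projections $P_s=P_{X_s}$ on $\Hom(U,X_S)$ commute. Let $P$ be their product.

\begin{proposition}\label{p:count}
Let $m_0,\dots,m_n$ be distinct parties, and let $y_l\in\End(X_{S_{m_l}})$ commute pairwise in $\End(X_S)$. Let $u=\bigotimes_{s\in S}u_s$, where the $u_s\colon U_s\to X_s$ are isometries with finite $U_s$. Then
$$u^*y_n\cdots y_1y_0u=u^*y_n\cdots y_1P(y_0u).$$
\end{proposition}

\begin{proof}
Say $S_{m_0}=\{1,\dots,k\}$, and combine the other sources into a single isometry $u_0\colon U_0\to X_0$. Since the network is square-free, each of $m_1,\dots,m_n$ has access to at most one of $1,\dots,k$. Hence $y_n\cdots y_1=Y_1\cdots Y_k$, where $Y_s\in\End(X_0X_s)$ and $y_0,Y_1,\dots,Y_k$ commute pairwise. Put
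$$\alpha=y_0(u_1\otimes\cdots\otimes u_k),\qquad \alpha^\perp=\alpha-P_1\cdots P_k\alpha,\qquad
\theta=u^*Y_1\cdots Y_ku_0 .$$
The domain of $\theta$ is $U_0X_1\cdots X_k$. Since $y_0u-P(y_0u)=u_0\otimes\alpha^\perp$, we must show that $\theta(1_{U_0}\otimes\alpha^\perp)=0$.

Let $Z=\bar U_0X_0$ and $w=(1\otimes u_0)r\colon\one\to Z$. Define
$$D_s=u_s^*Y_sw\colon X_s\to ZU_s,\qquad D=D_1\otimes\cdots\otimes D_k .$$
Note that each $D_s$ creates its own copy of $Z$.

\emph{Step 1: it suffices to prove $D\alpha^\perp=0$.} Fix $s$. In $\theta$ we may move $Y_s$ to the right of the other $Y_t$, and $u_s^*$ commutes with those $Y_t$. Thus $\theta$ is a left multiple of
$$u_s^*Y_su_0=(\bar r^*\otimes1)(1_{U_0}\otimes D_s),$$
and so of $D_s$. For $\varepsilon>0$, the contraction $g_s=(D_s^*D_s+\varepsilon)^{-1}D_s^*D_s$ satisfies $\|D_s(1-g_s)\|\le\sqrt\varepsilon$. Hence $\theta g_s\to\theta$ as $\varepsilon\to0$ for each $s$, and therefore $\theta g_1\cdots g_k\to\theta$. Since $g_1\cdots g_k$ is a left multiple of $D$, the claim follows.

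\emph{Step 2: $D\alpha^\perp=0$.} The morphism $y_0$ commutes with $Y_s$, whichever copy of $X_0$ the latter acts on. Moving $y_0$ to the left in $D\alpha$ gives
$$D\alpha=\eta^*(\xi_1\otimes\cdots\otimes\xi_k),\qquad
\eta^*=(u_1\otimes\cdots\otimes u_k)^*y_0,\qquad \xi_s=Y_s(w\otimes u_s)\colon U_s\to X_sZ .$$
Fix $s$, and apply $\xi_s$ after the other $\xi_t$. Lemma \ref{l:zig}, for $\xi_s$ and $\eta$ with $Y=X_s$, shows that $D\alpha$ is fixed by $P_Z$ acting on the $s$-th copy of $Z$. If $e$ is a finite projection on $Z$, then $e\otimes 1_{U_s}$ is finite. So $D\alpha$ is also fixed by $P_{ZU_s}$. This holds for every $s$, and \eqref{e:nat} gives $DP_1\cdots P_k\alpha=D\alpha$.
\end{proof}

\section{Archimedean Positivstellensatz for square-free networks}\label{s:pos}

\subsection{Quadratic modules}
For a convex cone $K$ in the real algebra $\sS^{\rm sa}$ of self-adjoint elements, let
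$$\overline K=\{a\in\sS^{\rm sa}\colon a+\varepsilon\in K\text{ for all }\varepsilon>0\}.$$
For $f\in\cA_W$ and $Y\subseteq W$, let $f^{(1)},f^{(2)},\dots$ denote copies of $f$ on copies of $W$ that share $Y$ and are otherwise disjoint. Put $\bar f_n=\frac1n\sum_{k\le n}f^{(k)}$.

\begin{lemma}\label{l:qm}
We have $\sig(f^{(1)\star}f^{(2)})\in\overline\Sigma$. Moreover, $\overline\Sigma$ and $\overline{\Sigma+\Pi}$ are archimedean quadratic modules in $\sS^{\rm sa}$.
\end{lemma}

\begin{proof}
If $g$ is unitary, then $2\pm\sig(g+g^\star)=\sig((1\pm g)^\star(1\pm g))\in\Sigma$. Hence for each $a\in\sS^{\rm sa}$ there is $N>0$ with $N\pm a\in\Sigma$. The first claim now follows from
$$\sig(\bar f_n^\star\bar f_n)=\sig(f^{(1)\star}f^{(2)})+\tfrac1n\big(\sig(f^\star f)-\sig(f^{(1)\star}f^{(2)})\big).$$

Every $c\in\sS^{\rm sa}$ equals $\sig(h)$ for some $h=h^\star$. Apply the first claim to $f\otimes h$, with $Y$ the colored set of $f$. This gives $c^2\sig(f^\star f)\in\overline\Sigma$. Replacing $f_k,g_k$ in \eqref{e:cones} with $f_k\otimes h,g_k\otimes1$, and keeping $F$, gives $c^2\Pi\subseteq\Pi$. Thus $c^2K\subseteq\overline K$ for $K=\Sigma$ and for $K=\Sigma+\Pi$. Choose $N$ with $N-c^2\in\Sigma$. For $a\in\overline K$ we get
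$$c^2a+\varepsilon N=c^2(a+\varepsilon)+\varepsilon(N-c^2)\in\overline K$$
for all $\varepsilon>0$. So $c^2a\in\overline K$.
\end{proof}

\subsection{From characters to models}
We use the Doplicher--Roberts theorem in the following form \cite{DR,Mug}. A small symmetric $C^*$-tensor category with conjugates, direct sums, subobjects and $\End(\one)=\C$ is equivalent to the category of finite-dimensional unitary representations of a compact group. Here the representations are graded by a central element of order at most two, and the flip carries Koszul signs. In particular, there is a symmetric unitary tensor functor $\Phi$ to finite-dimensional graded Hilbert spaces and even maps, and $\Phi(U)$ is purely even or purely odd for irreducible $U$.

\begin{proposition}\label{p:rec}
Let the network be square-free, and let $\varphi$ be a $\star$-character of $\sS$ that is nonnegative on $\Sigma$. Then the numbers $\varphi(\sig(x_{1,i_1,j_1}\cdots x_{M,i_M,j_M}))$ form a correlation in $\cQg$. If $\varphi$ is also nonnegative on $\Pi$, this correlation lies in $\cQ$.
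\end{proposition}

\begin{proof}
\emph{Step 1: a category.} Take as objects the words in $S$, viewed as colored sets. Let $\Hom_0(X,Y)$ be spanned by symbols $[W,f]$, where $W$ comes with injections $X\to W\leftarrow Y$ and $f\in\cA_W$. The symbols are linear in $f$, and $[W,f]=[W',\iota f]$ for every injection $\iota\colon W\to W'$ compatible with the maps from $X$ and $Y$. Define
$$[W',g]\circ[W,f]=[W\sqcup_YW',gf],\qquad [W,f]\otimes[W',g]=[W\sqcup W',f\otimes g],\qquad [W,f]^*=[W,f^\star].$$
In the last formula the two injections exchange roles. This is a symmetric monoidal $*$-category with unit $\one=\emptyset$ and $\End_0(\one)=\sS$. The flips are induced by bijections, and the interchange law is relation (b) for disjoint $\kappa,\kappa'$. Every $[W,f]$ factors as $\iota_Y^*f\iota_X$, where $\iota_X\colon X\to W$ and $\iota_Y\colon Y\to W$ are isometries.

Each $\xi\in\Hom_0(\one,Y)$ is a single symbol $[W,f]$, and $\xi^*\xi=\sig(f^{(1)\star}f^{(2)})$. By Lemma \ref{l:qm}, $\varphi(\xi^*\eta)$ is a semi-inner product on $\Hom_0(\one,Y)$. Let $\mathcal H(Y)$ be the associated Hilbert space. A morphism $T\in\Hom_0(X,Y)$ acts by $T\otimes1_Z$ as an operator
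$$\bigoplus_Z\mathcal H(XZ)\to\bigoplus_Z\mathcal H(YZ).$$
This operator is bounded, because $T$ is a linear combination of products of isometries, unitaries and coisometries. For the operator norm we have $\|T\otimes1\|=\|1\otimes T\|\le\|T\|$. Since $\varphi$ is multiplicative, $a\in\End_0(\one)$ acts as the scalar $\varphi(a)$.

Divide out the morphisms of norm zero, complete, and adjoin direct sums and subobjects. The result is a category $\cC$ as in Section \ref{s:cat}. It contains the one-letter words $X_s$, isometries $\Omega_s\colon\one\to X_s$, and projections $x_{m,i,j}\in\End(X_{S_m})$. Those of different parties commute in $\End(X_S)$. The numbers in the statement equal $\Omega^*x_{1,i_1,j_1}\cdots x_{M,i_M,j_M}\Omega$, where $\Omega=\bigotimes_s\Omega_s$.

\emph{Step 2: a graded model.} Let $\Phi$ be the Doplicher--Roberts functor on the finite objects of $\cC$. Let $H_s$ be the Hilbert space inductive limit of the $\Phi(e_sX_s)$ over the finite projections $e_s$ on $X_s$. It contains the even unit vector $\Phi(\Omega_s)$.

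Let $S'\subseteq S$ and $y\in\End(X_{S'})$. For $e=\bigotimes_{s\in S'}e_s$, the operators $\Phi(eye)$ on $\bigotimes_{s\in S'}\Phi(e_sX_s)$ are uniformly bounded and compatible under compression. So they are the compressions of a unique even operator $\tilde y$ on $\bigotimes_{s\in S'}H_s$. The map $y\mapsto\tilde y$ is linear, unital and positive. Because $\Phi$ is a symmetric tensor functor, this map commutes with extension from $S'$ to $S$.

Let $y,y'\in\End(X_S)$, and let $u$ be the inclusion of $eX_S$. The compression of $\tilde y\tilde y'$ to $\Phi(eX_S)$ is
$$\lim_{e'}\Phi(u^*ye'y'u)=\Phi\big(u^*yP(y'u)\big).$$
By Proposition \ref{p:count} and induction on $n$, it follows that
$$(y_n\cdots y_0)^\sim=\tilde y_n\cdots\tilde y_0$$
whenever $y_0,\dots,y_n$ are projections $x_{m,i,j}$ of distinct parties. For $n=1$, this shows that the POVMs $(\tilde x_{m,i,j})_j$ of different parties commute. For $n=M-1$, it shows that they have the required correlation.

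\emph{Step 3: no odd objects.} Assume that $\varphi$ is nonnegative on $\Pi$. For $\xi\colon\one\to XY$, put
$$\pur(\xi)=(\xi\otimes\xi)^*\sigma(\xi\otimes\xi)\in\C,$$
where $\sigma$ flips the two copies of $X$. Suppose first that $X,Y$ are words and $\xi=[W,f]$. Form $\bar f_n$ from copies sharing $X\sqcup Y$, and take $F=X$ and the single pair $f_1=g_1=\bar f_n$ in \eqref{e:cones}. The resulting element of $\Pi$ is an average of $n^4$ terms, which take a bounded number of distinct values. Every term involving four different copies of $f$ is mapped by $\varphi$ to $\pur(\xi)$. Letting $n\to\infty$ gives $\pur(\xi)\ge0$. By continuity, this holds for all $\xi\colon\one\to XY$ in $\cC$.

Now suppose that $\Phi(U)$ is odd for an irreducible finite $U$. Then so is $\Phi(\bar U)$. Exchanging two of four odd vectors produces a sign, so $\pur(\bar r)=-\tr(\varrho^2)<0$, where $\varrho$ is the ordinary reduced density matrix of $\Phi(\bar r)$. Being irreducible, $U$ and $\bar U$ embed isometrically into words $X$ and $Y$. These embeddings do not change $\pur(\bar r)$, a contradiction. Hence all $H_s$ are trivially graded, and Lemma \ref{l:models}(2) applies.
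\end{proof}

\begin{theorem}\label{t:pos}
For a square-free network, $\cQ$ and $\cQg$ are compact. For a Bell polynomial $\cB$:
\begin{enumerate}[\rm (1)]
\item $\cB\ge0$ on $\cQ$ if and only if $\cB+\varepsilon\in\Sigma+\Pi$ for all $\varepsilon>0$;
\item $\cB\ge0$ on $\cQg$ if and only if $\cB+\varepsilon\in\Sigma$ for all $\varepsilon>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Section \ref{s:prelim} and Proposition \ref{p:rec}, $\cQ$ and $\cQg$ are the sets of correlations of the characters that are nonnegative on $\overline{\Sigma+\Pi}$ and on $\overline\Sigma$, respectively. These quadratic modules are archimedean by Lemma \ref{l:qm}, so both sets of characters are compact. The Kadison--Dubois theorem \cite[Theorem 5.4.4]{Mar} states that $a+\varepsilon$ lies in an archimedean quadratic module for all $\varepsilon>0$ if and only if $\varphi(a)\ge0$ for all characters $\varphi$ nonnegative on the module. This gives (1) and (2).
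\end{proof}

\subsection{SDP hierarchy}
Define $\Sigma_d$ and $\Pi_d$ by allowing in \eqref{e:cones} only $W=S\times\{1,\dots,d\}$ and elements of degree at most $d$. These cones increase with $d$ and exhaust $\Sigma$ and $\Pi$. They are linear images of cones of positive semidefinite matrices. For $\Sigma_d$ the matrix is indexed by words, and for $\Pi_d$ there is one matrix for each $F$, indexed by pairs of words. Equality in $\sS$ is decidable, since the group elements up to relabeling form a basis. Hence
$$\beta_d=\inf\{\mu\colon\mu-\cB\in\Sigma_d+\Pi_d\},\qquad
\beta_d^{\rm gr}=\inf\{\mu\colon\mu-\cB\in\Sigma_d\}$$
are values of explicit SDPs. The dual of the second one maximizes $L(\cB)$ over unital functionals $L$ that are nonnegative on $\Sigma_d$. This is quantum inflation \cite{Wol} with $d$ copies of each source and words of length at most $d$. Its value lies between $\sup_{\cQg}\cB$ and $\beta_d^{\rm gr}$.

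\begin{corollary}\label{c:sdp}
For a square-free network, $\beta_d$ decreases to $\beta(\cB)=\max_{\cQ}\cB$. The values $\beta_d^{\rm gr}$ and the quantum inflation bounds decrease to $\max_{\cQg}\cB$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:pos} to $\max_{\cQ}\cB-\cB$ and to $\max_{\cQg}\cB-\cB$.
\end{proof}

Taking $\cB(q)=-\|q-p\|^2$ shows that the first hierarchy rejects every $p\notin\cQ$ at a finite level. Likewise, quantum inflation rejects exactly those $p$ that lie outside $\cQg$.

\section{Completeness and incompleteness of quantum inflation}\label{s:inf}

It remains to compare $\cQg$ with $\cQ$. Let $\C^{1|1}$ be $\C^2$ graded by the Pauli matrix $Z$, with the even unit vector as its state. Its other two Pauli matrices are odd anticommuting reflections, called \emph{Majorana operators}. Their product is a scalar multiple of $Z$.

The next proof uses auxiliary Majorana operators in the manner of \cite{VC}. For rings, a related equivalence of fermionic and qubit networks is given by Witczak-Krempa \cite[Theorem 6]{WK}.

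\begin{theorem}\label{t:cactus}
Suppose that the network is square-free and that no edge of its incidence graph lies on two cycles. Then $\cQg=\cQ$, so quantum inflation is complete.
\end{theorem}

\begin{proof}
Take a graded model, with grading operators $\Gamma_s$. An operator $E$ of party $m$ decomposes as $\sum_\pi E^\pi$. Here $\pi\subseteq S_m$ has even size, and $E^\pi$ is odd exactly on the sources in $\pi$. Let $m'\ne m$. At most one source is shared by $m$ and $m'$, so $E^\pi$ is a linear combination of conjugates of $E$ by products of the $\Gamma_s$ with $s\notin S_{m'}$. Hence $E^\pi$ commutes with the operators of $m'$. By the same argument, it commutes with their components.

A cycle through $m$ determines a pair of sources in $S_m$, and different cycles determine disjoint pairs. Call $\pi$ \emph{admissible} if it is a union of such pairs. The admissible sets form a group under symmetric difference. So the map $E\mapsto\sum_{\pi\text{ admissible}}E^\pi$ is an average of conjugations by products of the $\Gamma_s$. In particular, it is unital and positive.

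For every cycle $c$ and every source $s$ on $c$, tensor $H_s$ with $\C^{1|1}$. Assign the two Majorana operators of this factor to the two edges of $c$ at $s$, and write $\mu_{s,m}$ for the one assigned to the edge $sm$. If $s,m,s'$ are consecutive on $c$, put $\nu_{c,m}=\pm i\mu_{s,m}\mu_{s',m}$. These reflections commute with each other and with all $E^\pi$. Up to sign, $\prod_{m\in c}\nu_{c,m}$ is a product of grading operators of the new factors. Choose the signs so that it fixes $\Omega$.

For admissible $\pi\subseteq S_m$, let $\nu^\pi$ be the product of the $\nu_{c,m}$ over the pairs in $\pi$. Define
$$\hat E=\sum_{\pi\text{ admissible}}E^\pi\nu^\pi .$$
On each joint eigenspace of the $\nu_{c,m}$, this is the admissible part of $E$ conjugated by a product of the $\Gamma_s$. Hence the $\hat E_{m,i,j}$ form POVMs, and they commute for different parties. They are even on each enlarged source separately, so the Koszul signs do not affect them. They therefore form a trivially graded model.

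Finally, $\la\Omega,\prod_mE_m^{\pi_m}\Omega\ra$ vanishes unless every source lies in an even number of the $\pi_m$. In that case the edges $sm$ with $s\in\pi_m$ form a union of edge-disjoint cycles. Then all $\pi_m$ are admissible and $\prod_m\nu^{\pi_m}\Omega=\Omega$. So the correlation is unchanged, and it lies in $\cQ$ by Lemma \ref{l:models}(2).
\end{proof}

Theorem \ref{t:cactus} covers the triangle, all longer rings, and the trees of \cite{XKR}. The next example shows that $\Pi$ cannot be omitted in general. That fermions satisfy the inflation constraints was observed in \cite{MK}.

Consider parties $A,B,R_1,R_2,R_3$. For $k=1,2,3$, let a source $s_k$ join $A$ to $R_k$, and let a source $t_k$ join $B$ to $R_k$. The parties have $\pm1$-valued observables $A_1,A_2$, then $B_1,B_2$, and a single $R_k$ each. Let
$$\cB=\la A_1(B_1+B_2)R_1R_2\ra+\la A_2(B_1-B_2)R_2R_3\ra .$$

\begin{proposition}\label{p:theta}
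In this network $\beta(\cB)<2\sqrt2$, while every quantum inflation bound is at least $2\sqrt2$.
\end{proposition}

\begin{proof}
Let each source be $\C^{1|1}$, with Majorana operators $\mu$ and $\mu'$. Put
$$A_1=i\mu_{s_1}\mu_{s_2},\quad A_2=i\mu_{s_2}\mu_{s_3},\quad B_+=\pm i\mu_{t_1}\mu_{t_2},\quad B_-=\pm i\mu_{t_2}\mu_{t_3},\quad R_k=i\mu'_{s_k}\mu'_{t_k}.$$
Up to sign, $A_1B_+R_1R_2$ and $A_2B_-R_2R_3$ are products of grading operators. Choose the signs so that both fix $\Omega$. Since $B_+$ and $B_-$ anticommute, $B_{1,2}=(B_+\pm B_-)/\sqrt2$ are reflections. This graded model has $\cB=2\sqrt2$.

In a projective quantum model, $\cB$ is a CHSH expression in $A_1R_1R_2$, $A_2R_2R_3$ and $B_1,B_2$, so $\cB\le2\sqrt2$. Since $\cQ$ is compact, it suffices to exclude equality. If equality holds, Lemma \ref{l:chsh} gives
$$R_1R_2\Omega=A_1B_+\Omega,\qquad R_2R_3\Omega=A_2B_-\Omega,\qquad A_1A_2\Omega=-A_2A_1\Omega.$$
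The right-hand sides of the first two equations are product vectors across $s_1s_2s_3|t_1t_2t_3$. Schmidt rank is multiplicative, so $R_k(\Omega_{s_k}\otimes\Omega_{t_k})=\xi_k\otimes\eta_k$ for some unit vectors $\xi_k,\eta_k$. The slice $r_k=\la\eta_k|R_k|\Omega_{t_k}\ra$ lies in $\cF_{s_k,R_k}$ and satisfies $r_k\Omega_{s_k}=\xi_k$. Hence $A_1\Omega=c\,r_1r_2\Omega$ and $A_2\Omega=c'r_2r_3\Omega$ for some scalars $c,c'$. The $r_k$ commute with each other and with $A_1,A_2$. So
$$A_1A_2\Omega=cc'r_1r_2^2r_3\Omega=A_2A_1\Omega,$$
which contradicts the third equation.
\end{proof}

\section{Nonexistence of a convergent hierarchy for the remaining networks}\label{s:no}

Fix a network that has no redundant source and is not square-free. Then two parties $A,B$ share two sources $s,t$. Choose $C\in N_s\setminus N_t$ and $D\in N_t\setminus N_s$.

We use the following form of $\mathrm{MIP}^*=\mathrm{RE}$ \cite[Section 12]{MIP}. From a Turing machine $\mathsf T$ one can compute a two-player game with these properties.
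\begin{itemize}
\item If $\mathsf T$ halts, the game has a perfect finite-dimensional projective strategy on a maximally entangled state.
\item Otherwise, every tensor product strategy wins with probability at most $\frac12$.
\end{itemize}
In the first case, \cite{MIP} provides a perfect projective consistent strategy. Its measurements commute with the reduced states, so one may restrict to an eigenspace to make the state maximally entangled. In the second case, the bound extends from finite to infinite dimensions by compression.

\begin{theorem}\label{t:hard}
From $\mathsf T$ one can compute a Bell polynomial $\cB_{\mathsf T}$ with coefficients in $\mathbb Q(\sqrt2)$ such that $\beta(\cB_{\mathsf T})=0$ if $\mathsf T$ halts, and $\beta(\cB_{\mathsf T})<0$ otherwise.
\end{theorem}

The idea is to certify that the game measurements of $B$ act only on $H_s$, and those of $A$ only on $H_t$. Party $A$ then exchanges its shares of the two sources. This produces a winning state that is entangled across $H_s\otimes H_t$, and hence a tensor product strategy.

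\subsection{The intended model}
Suppose that $(a_{x,i})_i$ and $(b_{y,j})_j$ form a perfect strategy on the maximally entangled state of $\C^d\otimes\C^d$. Give each of $A$ and $B$ the space $\C^d\otimes\C^2$, and let $\Xi$ be the standard maximally entangled vector between them. On input $y$, party $B$ measures $(b_{y,j})_j$ together with the Pauli matrix $Z$ on $\C^2$. Write $z_y$ for the second part of this measurement. List all reflections $z_y$ and $(2b_{y,j}-1)z_y$ as $r_1,\dots,r_n$. Each of them anticommutes with the Pauli matrix $X$ on $\C^2$.

Let $R=N_s\setminus\{A,B\}$ and $R^+=R\cup\{A\}$. Give $A$ a register with basis $|0\ra,\dots,|n\ra$. Give each $m\in R$ a register with basis $|0\ra$ and $|k,\delta\ra$, where $1\le k\le n$ and $\delta\in\{0,1\}$. Let $\Omega_s$ be the normalization of
\begin{equation}\label{e:state}
\Xi\otimes|0\ra_A\otimes\bigotimes_{m\in R}|0\ra_m+\sum_{k=1}^n\sum_{\delta\in\{0,1\}^R}r_k^{|\delta|}\,\Xi\otimes|k\ra_A\otimes\bigotimes_{m\in R}|k,\delta_m\ra_m ,
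\end{equation}
where $|\delta|=\sum_m\delta_m$ and $r_k$ acts on the share of $B$. Call the label $0$ or $k$ of a register its \emph{flag}. The source $t$ is defined in the same way, with $A,B$ exchanged, $a$ in place of $b$, and $D$ in place of $C$. All other sources are trivial.

\subsection{Tests}
Each measurement named above or below receives its own input. In an arbitrary projective model, the same symbols denote the corresponding functions of the measurements for these inputs. An \emph{event} of a group of parties is a projection determined by their outputs for fixed inputs. If $e,f$ are events of disjoint groups, then $\|(e-f)\Omega\|^2$ is an affine function of the correlation.

A \emph{test} is an affine equation in the correlation. The following tests hold in the intended model, and can be written down from the game alone. Tests (T1)--(T3) concern $s$, and their analogs for $t$ are also imposed.

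\smallskip
\noindent(T1) Each $m\in R^+$ can measure its register in the given basis. Let $F_m^k$ be the event that the flag is $k$. We test that $F_m^k\Omega=F_C^k\Omega$ for all $m$ and $0\le k\le n$. Put $\Omega_0=F_C^0\Omega$. Party $A$ can measure $z^\circ=Z$ on its factor $\C^2$, and we test that $z_y\Omega_0=z^\circ\Omega_0$.

\smallskip
\noindent(T2) For $k\ge1$, each $m\in R^+$ has a measurement containing two events $e_m^{k,\pm}$. For $m\in R$ they project onto $|k,0\ra\pm|k,1\ra$. For $m=A$ they project onto flag $k$ and eigenvalue $\pm1$ of the transpose of $r_k$. We test that $\zeta^{k,\pm}=e_m^{k,\pm}\Omega$ is independent of $m$, and that
$$r_k\zeta^{k,\pm}=\pm\zeta^{k,\pm},\qquad \zeta^{k,+}+\zeta^{k,-}=F_A^k\Omega .$$
These hold for \eqref{e:state}, where the sum over $\delta$ is $\prod_{m\in R}(|k,0\ra_m+r_k|k,1\ra_m)$ applied to $\Xi$.

\smallskip
\noindent(T3) Fix $k\ge1$. Let $h_m$ be the event, in the measurement of (T1), that the register lies in the span of $|0\ra$ and $|k,0\ra$; for $m=A$ use $|0\ra$ and $|k\ra$. Each $m\in R$ has a further measurement. It reports whether the register lies in this plane, which is an event $h_m'$. It also reports a reflection $X_m$, equal to the Pauli matrix $X$ on the plane and to $1$ elsewhere. Party $A$ has two measurements of this kind, with reflections $A_{1,2}$ equal to $(Z\pm X)/\sqrt2$ on the plane.

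For each of these measurements we require $h_m'\Omega=h_m\Omega$. This is done by testing that both sides equal $g_m\Omega$, for an event $g_m$ of the other parties. For $m=A$ take $g_m=F_C^0+F_C^k$. For $m\in R$, let $A$ and the rest of $R$ measure their registers, while $A$ and $B$ also measure $X$ on their factors $\C^2$. The product of these two signs is $(-1)^{|\delta|}$. So the outputs determine the flag and $\delta_m$, and hence the value of $h_m$.

Put $\Theta=\prod_{m\in R^+}h_m\Omega$, and note that any $h_m$ may be replaced by $h_m'$ here. With $Z_C=2F_C^0-1$ and $X_R=\prod_{m\in R}X_m$, the equation
$$\big\la\Theta,\big(Z_C(A_1+A_2)+X_R(A_1-A_2)\big)\Theta\big\ra=2\sqrt2\,\|\Theta\|^2$$
is therefore affine in the correlation, and we test it. It holds in the intended model, where $\Theta$ carries a GHZ state on the planes.

\smallskip
\noindent(T4) Let $\Omega'=F_C^0F_D^0\Omega$. We test that $\|\Omega'\|^2$ has its intended positive value. In the intended model, $\Omega'$ carries $\Xi\otimes\Xi$, with one factor from each source. Consider the following measurements of $A$:
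\begin{itemize}
\item the game measurements on $t$, with projections $a_{x,i}$;
\item the same measurements on $s$, with projections $a_{x,i}'$;
\item the flip $u$ of its two copies of $\C^d\otimes\C^2$;
\item for each $x,i$, the spectral measurements of $v_\pm=u\pm q$, where $q=2a_{x,i}-1$.
\end{itemize}
Since $(uq)^4=1$, the eigenvalues of $v_\pm$ lie in $\{0,\pm\sqrt2,\pm2\}$. Party $B$ can perform the transposes of all these measurements, marked by $\circ$. We test $E\Omega'=E^\circ\Omega'$ for each of their projections $E$.

For a real linear combination $c$ of these projections, $\|c\Omega'\|^2=\la\Omega',cc^\circ\Omega'\ra$ is then affine in the correlation. With $q'=2a_{x,i}'-1$, we test $c\Omega'=0$ for
\begin{equation}\label{e:jordan}
c=v_\pm-(u\pm q)\qquad\text{and}\qquad c=v_+^3-v_-^3-6q-2q'.
\end{equation}
These hold in the intended model, because $uqu=q'$ there, and because any two reflections satisfy
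\begin{equation}\label{e:cube}
(u+q)^3-(u-q)^3=6q+2uqu.
\end{equation}
Finally, we test $\la\Omega',a'_{x,i}b_{y,j}\Omega'\ra=0$ for all losing answers $i,j$ to questions $x,y$ of positive probability.

\subsection{Soundness}
\begin{proof}[Proof of Theorem \ref{t:hard}]
Write the tests as $\ell_1=\ell_2=\cdots=0$, and let $\cB_{\mathsf T}=-\sum\ell_\nu^2$. If $\mathsf T$ halts, the intended model shows that $\beta(\cB_{\mathsf T})=0$.

Conversely, suppose that $\cB_{\mathsf T}\to0$ along a sequence of projective models. In each model, let $Q$ be the product of the projections onto $\Omega_{s'}$ in $H_{s'}$, over $s'\in S_B\setminus\{s\}$. For an operator $b$ of $B$, let $\tilde b\in\cF_{s,B}$ be its slice with respect to these vectors. Then $QbQ=\tilde bQ=Q\tilde b$. Define $\tilde a\in\cF_{t,A}$ analogously for operators $a$ of $A$.

Pass to an ultraproduct of the Hilbert spaces, vectors and operators. All algebraic relations persist, and all tests now hold exactly.

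\emph{Step 1: $b_{y,j}\Omega_0=\tilde b_{y,j}\Omega_0$.} Let $s'\in S_B\setminus\{s\}$. Since $s$ is not redundant, some $m\in N_s$ has no access to $s'$, and necessarily $m\in R^+$. An event of $m$ commutes with the projection onto $\Omega_{s'}$. Hence (T1) and (T2) show that $Q$ fixes $\Omega_0$ and all $\zeta^{k,\pm}$. As $\zeta^{k,\pm}$ is an eigenvector of $r_k$, we get $r_k\zeta^{k,\pm}=\tilde r_k\zeta^{k,\pm}$. Thus $r_k-\tilde r_k$ annihilates $F_A^k\Omega=F_C^k\Omega$.

By (T3) and Lemma \ref{l:chsh}, we have $Z_CX_R\Theta=-X_RZ_C\Theta$ and $X_R\Theta=A_-\Theta$, where $A_-=(A_1-A_2)/\sqrt2$. By (T1), we have $F_C^0\Theta=\Omega_0$. Therefore
$$\Omega_0=F_C^0\Theta=X_RA_-(1-F_C^0)\Theta=X_RA_-\Big(\prod_{m\in R^+}h_m\Big)F_C^k\Omega .$$
None of the operators on the right belongs to $B$, so they commute with $r_k-\tilde r_k$. We conclude that $r_k\Omega_0=\tilde r_k\Omega_0$ for all $k$.

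Write $2b_{y,j}-1=r_kz_y$, and recall that $z_y$ is itself one of $r_1,\dots,r_n$. Then
$$r_kz_y\Omega_0=z^\circ r_k\Omega_0=z^\circ\tilde r_k\Omega_0=\tilde r_kz_y\Omega_0=\tilde r_k\tilde z_y\Omega_0 .$$
This vector is fixed by $Q$. So $b_{y,j}\Omega_0=Qb_{y,j}Q\Omega_0=\tilde b_{y,j}\Omega_0$.

\emph{Step 2: a tensor product strategy.} Multiply the identity of Step 1 by $F_D^0$, and argue symmetrically for $t$. This gives
$$b_{y,j}\Omega'=\tilde b_{y,j}\Omega',\qquad a_{x,i}\Omega'=\tilde a_{x,i}\Omega'.$$
Put $\psi=u\Omega'=u^\circ\Omega'$, a nonzero vector. The operator $u$ belongs to $A$, so it commutes with $b_{y,j}-\tilde b_{y,j}$. The operator $u^\circ$ belongs to $B$, so it commutes with $a_{x,i}-\tilde a_{x,i}$. Hence
$$b_{y,j}\psi=\tilde b_{y,j}\psi,\qquad a_{x,i}\psi=\tilde a_{x,i}\psi .$$

Consider the algebra generated by the projections of $A$ listed in (T4). The elements annihilating $\Omega'$ form a two-sided ideal in it, since $cE\Omega'=E^\circ c\Omega'$. Computing modulo this ideal, \eqref{e:jordan} and \eqref{e:cube} give $ua_{x,i}u\Omega'=a'_{x,i}\Omega'$. For losing answers, therefore,
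$$\la\psi,\tilde a_{x,i}\tilde b_{y,j}\psi\ra=\la\psi,a_{x,i}b_{y,j}\psi\ra=\la\Omega',ua_{x,i}u\,b_{y,j}\Omega'\ra=\la\Omega',a_{x,i}'b_{y,j}\Omega'\ra=0.$$

In each model of the sequence, $(\tilde a_{x,i})_i$ is a POVM on the tensor factor $H_t$, and $(\tilde b_{y,j})_j$ is a POVM on the tensor factor $H_s$. Together with the normalization of $u\Omega'$, they form a tensor product strategy. Its winning probability tends to $1$ along the ultrafilter. Hence $\mathsf T$ halts.
\end{proof}

\begin{corollary}\label{c:no}
Suppose that a network has no redundant source and is not square-free. Then no algorithm, given a Bell polynomial $\cB$ with rational coefficients, outputs a sequence of rational upper bounds converging to $\beta(\cB)$. In particular, quantum inflation is incomplete for this network.
\end{corollary}

\begin{proof}
Correlations have entries in $[0,1]$. So we can compute rational polynomials $\cB_l$ with $\cB_{\mathsf T}\le\cB_l\le\cB_{\mathsf T}+1/l$ on $\cQ$. Run the supposed algorithm on all $\cB_l$ in parallel. By Theorem \ref{t:hard}, a negative bound appears if and only if $\mathsf T$ does not halt. This would make the halting problem decidable. The last claim follows because SDP values can be computed to any precision, for instance by quantifier elimination.
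\end{proof}

\end{document}
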